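\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}

\begin{document}
\title{On asymptotic stability of moving kinks with an internal mode
for short-range relativistic Ginzburg--Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove scattering near a kink with one internal mode for
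relativistic scalar field equations in one space dimension. The nonlinearity
may vanish at the vacua to any order $p>3$. The perturbation has to be small
only in the energy norm with a weight $\jp x^\sigma$, $\sigma>1/2$, and no
symmetry is assumed. In the global energy norm, the solution splits into a moving
kink and a free Klein--Gordon wave. The kink can drift logarithmically from
uniform motion, and we compute the drift. For odd solutions and $p\ge5$ the
remainder is $O(t^{-1/2})$, and this exponent is optimal. Earlier scattering
theorems for kinks with an internal mode required odd data and $p\ge 4$.
\end{abstract}

\section{Introduction}

We study the long time behavior of real solutions, close to a kink, of
\begin{equation}\label{e}
\psi_{tt}=\psi_{xx}+F(\psi),\qquad F=-U',\qquad x\in\R .
\end{equation}
The mass at the vacua is normalized to one by scaling.
\medskip\\
{\bf Condition U1.} {\it $U\in C^{4,\alpha}_{\rm loc}(\R)$ with some
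$\alpha\in(0,1]$. There are $a_-<a_+$ such that $U(a_\pm)=U'(a_\pm)=0$, $U>0$ on
$(a_-,a_+)$, and for some $p\in(3,5]$}
\begin{equation}\label{flat}
U''(\psi)=1+O(|\psi-a_\pm|^{p-1}),\qquad\psi\to a_\pm .
\end{equation}
Thus $U'''$ and $U''''$ must vanish at the vacua, and this suffices with
$p=3+\alpha$. Flatter potentials are included in the case $p=5$.

The kink is the increasing solution of $s''=U'(s)$ with $s(\pm\infty)=a_\pm$.
Linearization at the kink leads to the operator
\[
H=-\partial_x^2+1+V,\qquad V=U''(s)-1,\qquad Hs'=0 .
\]
The functions $s-a_\pm$, $V$, $V'$ are $O(e^{-|x|})$ as $x\to\pm\infty$.
\medskip\\
{\bf Condition U2.} {\it The only eigenvalues of $H$ are $0$ and $\mu^2$, where
$1/2<\mu<1$. The equation $He=e$ has no bounded solution $e\ne0$.}
\medskip\\
Let $\vp$ be the internal mode, $H\vp=\mu^2\vp$, $\|\vp\|_{L^2}=1$, and put
$q=\frac12F''(s)\vp^2$.
\medskip\\
{\bf Condition U3} (Fermi Golden Rule). {\it $\int qe\,dx\ne0$ for some bounded
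solution of $He=4\mu^2e$.}
\medskip\\
By the {\it odd case} we mean that $U$ is even, $s$ and the initial data are
odd, and {\bf U2} is imposed only on odd functions: $\mu^2$ is the only odd
eigenvalue, and there is no bounded odd solution of $He=e$.

We prove that for all small, mildly localized perturbations of a kink
\begin{equation}\label{as}
(\psi,\psi_t)\sim S_c(x-y(t))+W_0(t)\Phi,\qquad t\to+\infty,
\end{equation}
in $H^1\oplus L^2$. Here $S_c$ is the kink with velocity $c$, and $W_0(t)$ is the
free Klein--Gordon group. The closest earlier results are the following.
\medskip\\
$\bullet$ {\it Scattering with an internal mode.} Kopylova and Komech \cite{KK1}
proved \eqref{as} in the odd case, with remainder $O(t^{-1/3})$. They require
\eqref{flat} with $p=13$, a weight $\sigma>5/2$, and data in
$W^{2,1}\oplus W^{1,1}$. Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} recently
reached the quartic nonlinearity $p=4$, for data of high Sobolev regularity
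dominated by the internal mode. Their application to kinks concerns odd
perturbations, and they describe $p=4$ as essentially the limit of their
analysis.
\medskip\\
$\bullet$ {\it Scattering without an internal mode.} Moving kinks for flat
potentials are treated in \cite{KK2}. Modified scattering is proved in
\cite{GP,LS} for odd perturbations, and in \cite{CL} for general perturbations of
the sine-Gordon kink.
\medskip\\
$\bullet$ {\it Local asymptotic stability.} Convergence on bounded intervals is
proved in \cite{KMM,KM,CM} for odd data, and in \cite{KMMV} for moving kinks
without internal modes. Chen, Li and Yang \cite{CLY} obtained it for moving kinks
with one internal mode under a repulsivity condition. They also report
independent work of Kowalczyk and Martel on several modes. The theorems of
\cite{KMM,KM,CM,KMMV,CLY} need neither weights nor \eqref{flat}. They give no
rates and do not describe the radiation.
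\medskip\\
$\bullet$ {\it The $\phi^4$ model.} Dispersive estimates for odd data of size
$\ve$ are known up to times of order $\ve^{-4+}$ \cite{DM}. This model violates
\eqref{flat}, and we do not treat it.
\medskip

Compared with \cite{KK1,CDKP}, we remove the symmetry, cover the whole
short-range interval $p>3$, and work at energy regularity. For $p=3$ one cannot
expect \eqref{as}, since logarithmic phase corrections appear already near the
vacuum \cite{De}.

The damping of the internal mode is derived by the method of
\cite{Sig,SW,BS,KK1}. We freeze the linearized operator as in \cite{BP}, and we
control the velocity through the momentum, which is also the device of
\cite{CLY}. The other ingredients are as follows.
\medskip\\
i) The radiation on each side of the kink is treated as a solution of a constant
coefficient Dirichlet problem with a localized source. No distorted Fourier
transform is needed.
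\medskip\\
ii) This source decays only like $t^{-1}$, so the profile of the radiation has
just under half a power of spatial weight. We propagate this fractional weight by
comparing nonlinear solutions whose sources are switched off at dyadic times. This
is a nonlinear interpolation in the spirit of \cite{Ta}, between Alinhac's
weighted flux estimate \cite{Al} and an estimate for the Lorentz boost \cite{Kl}.
It works for every $p>3$. (A dyadic interpolation of linear estimates is used in
\cite{CDKP}.)
\medskip\\
iii) The waves which the nonlinearity sends back to the kink decay in the mean
faster than $t^{-1}$. This gain absorbs the losses caused by the drift of the kink.
\medskip\\
iv) The final rest frame of the kink is found by shooting over Lorentz boosts.
Compare the topological argument of \cite{CMM} and the use of boosts in
\cite{KSV}.
\medskip

Section \ref{s2} states the theorems, and Section \ref{s3} the decay estimates.
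The equations for the components of the solution are derived in Section \ref{s4}
and estimated in Section \ref{s5}. We choose the frame in Section \ref{s6} and
obtain the asymptotics in Section \ref{s7}. Appendices A and B prove two
estimates used on the way. Appendix C gives examples.

\section{Main results}\label{s2}

Let $L^2_\sigma$ and $E_\sigma$ be the spaces with the norms
\[
\|v\|_{L^2_\sigma}=\|\jp x^\sigma v\|_{L^2},\qquad
\|(v_1,v_2)\|^2_{E_\sigma}=\int\jp x^{2\sigma}(|v_1|^2+|v_1'|^2+|v_2|^2)\,dx,
\]
and let $E=E_0$. We write $Y=(\psi,\psi_t)$ and
$S_c(x)=(s(\gamma x),-c\gamma s'(\gamma x))$, where $\gamma=(1-c^2)^{-1/2}$.
The bracket $\jp{v,w}=\int vw\,dx$ is bilinear.

Let $P$ be the orthogonal projector onto $\{s',\vp\}^\perp$, and put
$k_*=\sqrt{4\mu^2-1}$. Define
\begin{equation}\label{phi}
\phi_0=H^{-1}Pq,\qquad \phi_2=(H-4\mu^2+i0)^{-1}Pq .
\end{equation}
Then $\phi_0$ decays, while $\phi_2\sim A_\pm e^{-ik_*|x|}$ as $x\to\pm\infty$.
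If $A_+=A_-=0$, integration by parts gives $\int qe=\int(Pq)e=0$ for every bounded
solution of $He=4\mu^2e$. So {\bf U3} allows us to set
\begin{equation}\label{GL}
\Gamma=\frac{2k_*}\mu\big(|A_+|^2+|A_-|^2\big)>0,\qquad
\Lambda=\frac{2k_*^2\big(|A_+|^2-|A_-|^2\big)}{M\Gamma^2},\qquad M=\|s'\|^2_{L^2}.
\end{equation}
If $U$ is even, then $\phi_2$ is odd and $\Lambda=0$.

\begin{theorem}\label{main}
Assume {\bf U1--U3}. Let $\sigma>1/2$ and $|c_0|<1$. If
$d_0=\|Y(0)-S_{c_0}\|_{E_\sigma}$ is small enough, then the solution of \eqref{e}
is global, and
\begin{equation}\label{S}
Y(x,t)=S_c(x-y(t))+W_0(t)\Phi+r(x,t)
\end{equation}
with $|c-c_0|\le Cd_0$ and $\Phi\in E$. As $t\to+\infty$,
\begin{gather}
\|r(t)\|_E=O(t^{-\lambda})\quad\text{for every }\lambda<\tfrac14\min\{1,p-3\},
\label{rate}\\
y(t)=ct+\iota\Lambda\sqrt{1-c^2}\,\log t+y_0+O(t^{-\kappa_1}),\label{drift}
\end{gather}
where $\kappa_1>0$, $y_0\in\R$ and $\iota\in\{0,1\}$. One has $\iota=1$ if
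$Y(0)=S_0+\epsilon(\vp,0)$ with small $\epsilon>0$.
\end{theorem}

The number $\iota$ tells whether the internal mode stays excited. In the final
rest frame its complex amplitude satisfies
$|z(t)|^2=\iota/(\Gamma t)+O(t^{-1-\kappa_1})$. Appendix C contains potentials with
$\Lambda\ne0$, so the logarithm in \eqref{drift} does occur.

\begin{theorem}\label{odd}
Assume {\bf U1--U3} in the odd case, and let $\sigma>1/2$. If
$\|Y(0)-S_0\|_{E_\sigma}$ is small enough, then \eqref{S} holds with $c=0$,
$y\equiv0$, and
\[
\|r(t)\|_E=O(t^{-(p-3)/4}).
\]
For $p=5$ the resulting exponent $1/2$ is optimal: if $Y(0)=S_0+\epsilon(\vp,0)$
with small $\epsilon>0$, then $\int_1^\infty\|r(t)\|_E^2\,dt=\infty$.
\end{theorem}

Theorem \ref{odd} with $p=5$ contains the main theorem of \cite{KK1}. The
statements for $t\to-\infty$ follow by time reversal.

We may assume $\sigma\le1$. We change $U$ outside a neighborhood of $[a_-,a_+]$ so
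that $U''$ is constant near infinity. Then $F$ is Lipschitz and solutions are
global. By \eqref{orb} below, our solutions never leave that neighborhood. We put
\[
\nu=(p-3)/4,\qquad g_\pm(v)=F(a_\pm+v)+v,\qquad\text{so that}\quad
|g_\pm'(v)|\les|v|^{p-1}.
\]

\section{Decay estimates}\label{s3}

\subsection{Decay in the mean}
For a function $\phi$ on $[0,\infty)$ put
\[
[\phi]_\lambda=\sup_{R\ge1}R^{\lambda-1/2}\|\phi\|_{L^2(R-1,2R-1)} .
\]
Functions on $[0,T]$ are extended by zero. A bound on $[\phi]_\lambda$ says that
$\phi=O(t^{-\lambda})$ in the mean. Splitting the integrals at $\tau=t/2$ and using
the Young and Cauchy inequalities, we get
\begin{equation}\label{conv}
\begin{aligned}
\Big[\int_0^t\jp{t-\tau}^{-3/2}\phi(\tau)d\tau\Big]_\lambda&\les[\phi]_\lambda,
&&1<\lambda<3/2,\\
\Big[\jp t^{-1}\!\int_0^t\jp{t-\tau}^{-1/2}\phi(\tau)d\tau\Big]_{\lambda+1/2}
&\les[\phi]_\lambda,&&0<\lambda<1 .
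\end{aligned}
\end{equation}

\subsection{Linear equations}
Let $A(v_1,v_2)=(v_2,-Hv_1)$, and let $P$ act on both components. We use the
following theorem of Komech and Kopylova \cite{KK3}. Its version for odd functions
is \cite[Proposition 3.1]{KK1}.

\begin{pro}\label{KKdecay}
Let $|V|+|V'|\les\jp x^{-6}$, let $He=e$ have no nonzero bounded solution, and let
$P$ be the projector onto the continuous subspace of $H$. Then
\begin{equation}\label{dec}
\|e^{At}PX\|_{E_{-3}}\les\jp t^{-3/2}\|X\|_{E_3}.
\end{equation}
If $V$ is even and there is no such odd solution, then \eqref{dec} holds for odd $X$.
\end{pro}

For the free equation we use the notation
\[
\K=\partial_t^2-\partial_x^2+1,\qquad\Omega=(1-\partial_x^2)^{1/2},\qquad
Z=t\partial_x+x\partial_t,\qquad\tau_\pm=\jp{t\pm|x|}.
\]
The {\it profile} of a real function $v$ is $f_v=e^{it\Omega}(v_t-i\Omega v)$. Thus
\[
\|f_v\|_{L^2}=\|(v,v_t)\|_E,\qquad\partial_tf_v=e^{it\Omega}\K v .
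\]
Mixed norms such as $L^1L^2=L^1_tL^2_x$ are taken over $t\ge0$. For a fixed
$\nu_1>0$ put
\[
\|v\|_{\mathcal X}=\sup_t\|f_v(t)\|_{L^2}+\|\tau_-^{-1/2-\nu_1}v\|_{L^2L^2}.
\]

\begin{lemma}\label{lin}
Let $\K v=Q+L$, where $L$ is odd in $x$. Then
\begin{gather}
\|v\|_{\mathcal X}\les\|f_v(0)\|_{L^2}+\|Q\|_{L^1L^2}+\|L\|_{L^2L^2_3},\label{l1}\\
\Big\|\int e^{it\Omega}L\,dt\Big\|_{L^2}\les\|L\|_{L^2L^2_3},\qquad
\Big\|\int e^{it\Omega}L\,dt\Big\|_{L^2_1}\les\|\jp tL\|_{L^2L^2_3},\label{l2}\\
\Big\|\int e^{it\Omega}\Omega^{-1}Q\,dt\Big\|_{L^2}\les
\|\tau_-^{1/2+\nu_1}Q\|_{L^2L^2}.\label{l3}
\end{gather}
\end{lemma}
\begin{proof}
The energy identity bounds $\sup\|f_v\|^2_{L^2}$, and also $\int v^2dt$ along each
line $t\pm x=a$, by a multiple of $\|f_v(0)\|^2_{L^2}+\iint|v_t\K v|$. Integrating
against $\jp a^{-1-2\nu_1}da$, we obtain the same bound for $\|v\|_{\mathcal X}^2$.
This proves \eqref{l1} for $L=0$. The case $Q=L=0$ gives \eqref{l3} by duality.

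Now let $Q=0$ and $f_v(0)=0$. After the Fourier transform in $t$, the solution is
given on $x>0$ by the Dirichlet kernel
\[
k^{-1}\sin(k\min\{x,x'\})\,e^{ik\max\{x,x'\}},\qquad k=\sqrt{(\omega+i0)^2-1},\quad
\Im k\ge0.
\]
This kernel times $\omega$ is $O(\jp x)$. Hence
$\|v_t(\cdot,x)\|_{L^2_t}\les\jp x\|L\|_{L^1_xL^2_t}$, and
$\iint|v_tL|\les\|L\|^2_{L^2L^2_3}$. This completes \eqref{l1} and gives the first
bound in \eqref{l2}. The second follows from the first and the identity
\begin{equation}\label{J}
xe^{it\Omega}=e^{it\Omega}(x+it\Omega^{-1}\partial_x),
\end{equation}
because $\|xL\|_{L^1L^2}\les\|\jp tL\|_{L^2L^2_3}$.
\end{proof}

\subsection{Nonlinear equation on the half-line}
Functions on $x>0$, including nonlinear terms, are extended to odd functions of
$x$. The next proposition is our key estimate. It is proved in Appendix A.

\begin{pro}\label{half}
Let $g=g_+$ or $g_-$. There are $\beta_0<1/2$, $\kappa\in(0,1/8)$ and
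$\delta_0,C>0$ with the following property. Let $v$ solve $\K v=g(v)+L$ for
$x,t>0$, with $v(t,0)=0$ and
\begin{equation}\label{hs}
\|(v,v_t)(0)\|_{E_\sigma}+\|\jp t^{\beta_0}L\|_{L^2L^2_3}\le\delta_0 .
\end{equation}
Let $w$ be the odd solution of $\K w=g(v)$ with the same initial data as $v$. Then
\begin{equation}\label{hc}
\|\tau_+^{1/2+\nu}g(v)\|_{L^2L^2}\le C,\qquad
\big[\|(w,w_t)\|_{E_{-3}}\big]_{1+\kappa}\le C .
\end{equation}
\end{pro}

\section{Decomposition of the dynamics}\label{s4}

In Sections \ref{s4} and \ref{s5}, $\psi$ is any solution with
$\|Y(0)-S_0\|_{E_\sigma}\le\ve\ll1$. The subscript $b$ denotes translation, as in
$s_b=s(\cdot-b)$. The same convention defines $H_b$ and $P_b$.

Since $H\ge\mu^2$ on $(s')^\perp$, energy conservation gives the orbital stability
of the kink \cite{HPW}. Thus for all $t\in\R$
\begin{equation}\label{split}
\psi=s_b+\zeta\vp_b+u,\qquad\jp{u,s_b'}=\jp{u,\vp_b}=0,
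\end{equation}
with $C^2$ functions $b(t)$, $\zeta(t)$, and
\begin{equation}\label{orb}
|b(0)|+|\dot b|+|\zeta|+|\dot\zeta|+\|(u,u_t)\|_E\les\ve,\qquad
\|(u,u_t)(0)\|_{E_\sigma}\les\ve .
\end{equation}
In the odd case $b\equiv0$ and $u$ is odd. We set
\begin{gather*}
z=\tfrac12(\zeta-i\dot\zeta/\mu),\qquad
\ell=\|(u,u_t)(t,\cdot+b)\|_{E_{-3}},\qquad\varrho=|z|+\ell+|\dot b|,\\
N_b(u)=F(s_b+u)-F(s_b)-F'(s_b)u .
\end{gather*}
Then $\zeta=z+\bar z$ and $\dot\zeta=i\mu(z-\bar z)$.

\begin{lemma}
With real constants $c_2,c_3$ we have
\begin{gather}
|\ddot b|+|\dot z-i\mu z|\les\varrho^2,\label{bz}\\
\ddot\zeta+\mu^2\zeta=c_2\zeta^2+c_3\zeta^3+2\zeta\jp{q_b,u}
+O(|z|^{3+\alpha}+\ell^2+\dot b^2),\label{zeta}\\
u_{tt}+H_bu=N_b(u)+\zeta^2(Pq)_b+\cR,\qquad
\|\cR(\cdot+b)\|_{L^2_3}\les|z|^3+\varrho(\ell+|\dot b|),\label{u}\\
\ell(t)^2\les\int_{t-1}^t(\ell^2+|z|^4+\dot b^2)\,d\tau .\label{pt}
\end{gather}
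\end{lemma}
\begin{proof}
Substitution of \eqref{split} into \eqref{e} gives
\[
u_{tt}+H_bu+(\ddot\zeta+\mu^2\zeta)\vp_b-\ddot b(s_b'+\zeta\vp_b')
=N_b(\zeta\vp_b+u)+2\dot b\dot\zeta\vp_b'-\dot b^2(s_b''+\zeta\vp_b'').
\]
For $e=s'$ or $e=\vp$, the orthogonality conditions imply
\begin{equation}\label{ort}
\jp{u_t,e_b}=\dot b\jp{u,e_b'},\qquad
\jp{u_{tt},e_b}=O\big((|\dot b|+|\ddot b|)\ell\big).
\end{equation}
Pairing the equation with $s_b'$ gives $|\ddot b|\les\varrho^2$. Next pair it with
$\vp_b$, use $\jp{\vp',\vp}=\jp{s',\vp}=0$, and expand $F$ to third order. This
gives \eqref{zeta}, and hence the rest of \eqref{bz}. To get \eqref{u}, apply $P_b$
and use \eqref{ort} together with
\[
\|(1-P_b)N_b(u)\|_{L^2}\les\ell^2,\qquad
|N_b(\zeta\vp_b+u)-N_b(u)-\zeta^2q_b|\les|\vp_b|(|\zeta||u|+|\zeta|^3).
\]
Finally, the energy identity for \eqref{u} with the weight $\jp{x-b}^{-6}$ gives
$\frac d{dt}\ell^2\les\ell^2+|z|^4+\dot b^2$. This implies \eqref{pt}.
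\end{proof}

The momentum $\cP=-\int\psi_t\psi_x\,dx$ is conserved. Let $\cP_u=-\int u_tu_x\,dx$.

\begin{lemma}
We have
\begin{gather}
\cP=M\dot b+\cP_u+O(\varrho|\dot b|+|z|\ell),\label{P1}\\
\dot\cP_u=\int\big(V_bu-\zeta^2(Pq)_b\big)u_x\,dx
+O\big(\ell|z|^3+\varrho\ell(\ell+|\dot b|)\big).\label{P2}
\end{gather}
\end{lemma}
\begin{proof}
For \eqref{P1}, insert \eqref{split} and use \eqref{ort} and
$\jp{\vp,\vp'}=\jp{\vp,s'}=0$. For \eqref{P2}, multiply \eqref{u} by $-u_x$ and
integrate. The term $N_b(u)u_x$ is a total $x$-derivative up to $O(s_b'|u|^3)$, so
it contributes $O(\ell^3)$.
\end{proof}

\section{Normal forms and a priori bounds}\label{s5}

\begin{pro}\label{apr}
There are $\eta,\delta,\ve_0,C>0$ such that the following holds for $\ve\le\ve_0$
and $0<T<\infty$. If
\begin{equation}\label{Bb}
|\dot b(t)|\le\delta\jp t^{\eta-1},\qquad0\le t\le T,
\end{equation}
then on $[0,T]$
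\begin{equation}\label{sharp}
|z|^2+\ell^2\le C\jp t^{-1},\qquad[\ell]_1\le C,\qquad
|\dot b(t)-\dot b(T)|\le C\jp t^{-1}.
\end{equation}
\end{pro}

The proof occupies this section. We first assume, in addition, that on $[0,T]$
\begin{equation}\label{B}
|z|^2\le\delta\jp t^{\eta-1},\qquad[\ell]_{1-\eta}\le\delta .
\end{equation}
The letter $n$ denotes absolute constants, which may change from line to line. We
fix $\eta$ small in terms of $n,\alpha,\kappa,\beta_0$, then $\delta$, and then
$\ve_0$. Implicit constants do not depend on $\delta$, $\ve$, $T$. By \eqref{Bb},
\eqref{B} and \eqref{pt},
\begin{equation}\label{crude}
\varrho\les\jp t^{\eta-1/2},\qquad\jp b\les\jp t^\eta,\qquad
|b(t)-b(\tau)|\les\jp t^{\eta-1}(t-\tau)\quad(0\le\tau\le t).
\end{equation}
In particular, moving the center of a weight between $0$, $b(\tau)$ and $b(t)$
costs at most a factor $\jp t^{n\eta}$.

\subsection{The far field}
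Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
\[
v_\pm(t,x)=\chi(x)u(t,\pm x)\quad(x>0),\qquad
\cG(t,x)=\sum_\pm\chi(\pm x)\,g_\pm\big(v_\pm(t,\pm x)\big).
\]
For $\pm x\ge2+|b|$ we have
\[
N_b(u)-\cG=u^2\int_0^1(1-\theta)\big(F''(s_b+\theta u)-F''(a_\pm+\theta u)\big)d\theta
=O(e^{-|x-b|}u^2).
\]
For the other $x$, both $N_b(u)$ and $\cG$ are $O(u^2)$. Therefore
\begin{equation}\label{NG}
\|N_b(u)-\cG\|_{L^2_3}\les\jp b^n\ell^2 .
\end{equation}
Now \eqref{u} gives
\begin{equation}\label{L}
\begin{gathered}
\K u=\cG+L_0,\qquad\K v_\pm=g_\pm(v_\pm)+L_\pm,\\
\|L_0\|_{L^2_3}+\|L_\pm\|_{L^2_3}\les\jp b^n(\ell+|z|^2+|\dot b|).
\end{gathered}
\end{equation}
Hence $[\|L_\pm\|_{L^2_3}]_{1-n\eta}\les\delta$. If $n\eta<1/2-\beta_0$ and
$\delta,\ve$ are small, then \eqref{hs} holds, with $L_\pm$ extended by zero for
$t>T$. Let $w_\pm$ be the functions from Proposition \ref{half}, and put
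\[
w(t,x)=\sum_\pm\chi(\pm x)w_\pm(t,\pm x),\qquad
\ell_w=\sum_\pm\|(w_\pm,\partial_tw_\pm)\|_{E_{-3}} .
\]
Then $[\ell_w]_{1+\kappa}\les1$.

\subsection{Normal form for $u$}
By \eqref{dec}, the integrals
\[
\boldsymbol\phi_j=\int_0^\infty e^{-ij\mu\tau}e^{A\tau}(0,Pq)\,d\tau,\qquad j=0,\pm2,
\]
converge in $E_{-3}$. The first components of $\boldsymbol\phi_0$ and
$\boldsymbol\phi_2$ are the functions \eqref{phi}, and
$\boldsymbol\phi_{-2}=\overline{\boldsymbol\phi_2}$. Define
\begin{equation}\label{tl}
\tilde\ell=\big\|(u,u_t)(t,\cdot+b)-z^2\boldsymbol\phi_2-2|z|^2\boldsymbol\phi_0
-\bar z^2\boldsymbol\phi_{-2}\big\|_{E_{-3}} .
\end{equation}

\begin{lemma}\label{nf}
$[\tilde\ell\,]_{1+\kappa/2}\les1$. In addition, $\ell\les|z|^2+\tilde\ell$ and
$\tilde\ell\les\ve$.
\end{lemma}
\begin{proof}
The last two bounds are clear.

{\it Step i)} Let $h=u-w$. Its initial data are supported in $[-2,2]$. The
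difference $\K w-\cG$ is a commutator supported in $[-2,2]$, and it is $O(\ell_w)$
in $L^2$. So \eqref{u}, \eqref{NG} and \eqref{crude} give
\[
h_{tt}+H_bh=\zeta^2(Pq)_b+\cR_1,\qquad
\big[\|\cR_1\|_{L^2_3}\big]_{1+\kappa-n\eta}\les1 .
\]
Fix $t$ and put $b_*=b(t)$. For $0\le\tau\le t$,
\[
h_{\tau\tau}+H_{b_*}h=\zeta^2(Pq)_{b_*}+\cR_1+\cR_2,
\]
where $\cR_2=(V_{b_*}-V_{b})h+\zeta^2\big((Pq)_b-(Pq)_{b_*}\big)$. By \eqref{crude},
\[
\|\cR_2(\tau)\|_{L^2_3}\les\jp t^{n\eta-1}(t-\tau)\,(\ell+\ell_w+|z|^2)(\tau).
\]
Apply $P_{b_*}$, Duhamel's formula and \eqref{dec}. The initial data contribute
$O(\jp t^{n\eta-3/2})$ in $E_{-3}$. By \eqref{conv}, the contributions of $\cR_1$
and $\cR_2$ are bounded in $[\,\cdot\,]_{1+\kappa-n\eta}$ and
$[\,\cdot\,]_{3/2-n\eta}$ respectively. Moreover, by \eqref{ort}, at time $t$
\[
\|(u,u_t)-P_{b_*}(h,h_t)\|_{E_{-3}}\les\jp t^{n\eta}(\ell_w+|\dot b|\ell).
\]
All these terms are admissible for small $\eta$.

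{\it Step ii)} The remaining term is the translate by $b_*$ of
\[
\int_0^te^{A\tau}(0,Pq)\,\zeta^2(t-\tau)\,d\tau,\qquad\zeta^2=z^2+2|z|^2+\bar z^2 .
\]
Let $m_j$, $j=2,0,-2$, denote these three monomials. By \eqref{bz},
$|\dot m_j-ij\mu m_j|\les\jp t^{3\eta-3/2}$. Hence for $0\le\tau\le t/2$
\[
|m_j(t-\tau)-e^{-ij\mu\tau}m_j(t)|\les
\jp t^{3\eta}\min\{\tau\jp t^{-3/2},\jp t^{-1}\}.
\]
The integral of this bound against $\jp\tau^{-3/2}d\tau$ is $O(\jp t^{3\eta-5/4})$.
The range $\tau\ge t/2$ contributes $O(\jp t^{\eta-3/2})$, both to the integral
above and to $m_j(t)\boldsymbol\phi_j$. Thus the integral equals
$\sum_jm_j(t)\boldsymbol\phi_j+O(\jp t^{3\eta-5/4})$ in $E_{-3}$.
\end{proof}

\subsection{Normal form for $z$}
Let $\Pi(z,\bar z)$ be a real homogeneous quartic polynomial, and let $\Pi_0$ be its
coefficient of $|z|^4$. By \eqref{bz}, there is a real quartic $\Pi_1$ such that
\begin{equation}\label{av}
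\Pi=\Pi_0|z|^4+\tfrac d{dt}\Pi_1+O(|z|^3\varrho^2).
\end{equation}
Multiply \eqref{zeta} by $\dot\zeta$ and use \eqref{tl}. We obtain
\begin{gather*}
\frac d{dt}\Big(2\mu^2|z|^2-\frac{c_2}3\zeta^3-\frac{c_3}4\zeta^4\Big)
=\Pi+O\big(|z|^2\tilde\ell+|z|(|z|^{3+\alpha}+\ell^2+\dot b^2)\big),\\
\Pi=2i\mu(z^2-\bar z^2)\jp{q,\,z^2\phi_2+2|z|^2\phi_0+\bar z^2\bar\phi_2}.
\end{gather*}
Here $\Pi_0=4\mu\Im\jp{q,\phi_2}$. Since $(H-4\mu^2)\bar\phi_2=Pq$, integration by
parts gives
\[
\Im\jp{q,\phi_2}=\Im\jp{Pq,\phi_2}=-k_*(|A_+|^2+|A_-|^2).
\]
So $\Pi_0=-2\mu^2\Gamma$. By \eqref{av}, there is a function $I=|z|^2+O(|z|^3)$ with
\begin{equation}\label{I}
\dot I=-\Gamma I^2+I_R,\qquad
|I_R|\les|z|^2\tilde\ell+|z|(|z|^{3+\alpha}+\ell^2+\dot b^2).
\end{equation}
Put $\kappa_1=\min\{\kappa,\alpha\}/4$. For small $\eta$, Lemma \ref{nf},
\eqref{Bb} and \eqref{B} imply
\begin{equation}\label{IR}
\int_t^T|I_R|\,d\tau\les\jp t^{-1-\kappa_1}.
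\end{equation}

\subsection{Proof of Proposition \ref{apr}}
The function $\bar I=I+\int_t^T|I_R|$ satisfies
\[
\dot{\bar I}\le-\Gamma I^2\le-\tfrac\Gamma2\bar I^2+C(1+t)^{-2},\qquad\bar I(0)\le C .
\]
Comparison with a large multiple of $(1+t)^{-1}$ gives $|z|^2\les\jp t^{-1}$. Then
Lemma \ref{nf} gives $[\ell]_1\les1$, and \eqref{pt} gives $\ell^2\les\jp t^{-1}$.

These bounds imply \eqref{B} with $\delta/2$ in place of $\delta$ for times
$t\ge T_0$, where $T_0$ depends only on $\delta$ and $\eta$. For bounded times the
same improvement follows from \eqref{orb} if $\ve_0$ is small. A continuity argument
in $T$ therefore removes the assumption \eqref{B}.

Finally, \eqref{P2} now gives $\int_t^T|\dot\cP_u|\les\jp t^{-1}$. The error in
\eqref{P1} is $O(\jp t^{-1})$, and $\cP$ is constant. This proves the last bound in
\eqref{sharp}. \qed

\section{Choice of the Lorentz frame}\label{s6}

In the odd case $b\equiv0$, so \eqref{Bb} holds for all $T$ and this section is not
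needed. Let $\psi$ be as in Theorem \ref{main}, with $d_0>0$. Put
\[
\Psi=\psi-s(\gamma_0(x-c_0t)),\qquad\gamma_0=(1-c_0^2)^{-1/2}.
\]
For $c$ near $c_0$ consider the boosted solution
\[
\psi^c(t',x')=\psi\big(\gamma(t'+cx'),\gamma(x'+ct')\big),\qquad
Y^c=(\psi^c,\partial_{t'}\psi^c).
\]
In the new frame the unperturbed kink has velocity $\tilde c=(c_0-c)/(1-c_0c)$. The
following lemma is proved in Appendix B.

\begin{lemma}\label{boost}
For small $d_0$, uniformly for $c$ near $c_0$ and for $R\ge1$, $t\in\R$,
\begin{equation}\label{ext}
\|Y^c(0)-S_{\tilde c}\|_{E_\sigma}\les d_0,\qquad
\int_{|x|\ge R+|t|}(\Psi^2+\Psi_x^2+\Psi_t^2)\,dx\les d_0^2R^{-2\sigma}.
\end{equation}
\end{lemma}

\begin{pro}\label{frame}
There is $c$ with $|c-c_0|\les d_0$ such that $\psi^c$ satisfies \eqref{Bb} for all
$T$.
\end{pro}
\begin{proof}
We write $t$ for $t'$. Let $|\tilde c|\le Kd_0$, with a large constant $K$. Then
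Section \ref{s4} applies to $\psi^c$ with $\ve=CKd_0$. By Lemma \ref{boost}, the
momentum of $\psi^c$ is $M\tilde c+O(d_0+\tilde c^2)$. By \eqref{P1} and
\eqref{orb},
\begin{equation}\label{bdot}
\dot b(t)=\tilde c+O(d_0+K^2d_0^2)\qquad\text{for all }t .
\end{equation}
The function $\psi$ is bounded and continuous, and $b$ is the locally unique root of
$\jp{\psi^c(t)-s_b,s_b'}=0$. Hence $b$ is continuous in $(\tilde c,t)$. Since
$\ddot b$ is uniformly bounded, $\dot b$ is continuous in $(\tilde c,t)$ as well.

Put $\Theta(t)=\delta\jp t^{\eta-1}$. Let $\mathcal C_\pm$ be the set of
$\tilde c\in[-Kd_0,Kd_0]$ for which there is $t\ge0$ with
\[
\pm\dot b(t)>\Theta(t)/2,\qquad|\dot b|<\Theta\ \text{ on }[0,t].
\]
Both sets are relatively open. Fix $K$ large and take $d_0$ small. For
$\tilde c=\pm Kd_0$, \eqref{bdot} shows that $\pm\dot b$ is small at $t=0$ and is
bounded below by a positive number. Hence $\pm Kd_0\in\mathcal C_\pm$.

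The two sets are disjoint. Otherwise there would be times $t_1<t_2$ as in their
definitions, with opposite signs of $\dot b$. Proposition \ref{apr} with $T=t_2$
would give
\[
\Theta(t_1)/2<|\dot b(t_1)-\dot b(t_2)|\le C\jp{t_1}^{-1}.
\]
So $t_1$ would be bounded independently of $d_0$. For small $d_0$ this contradicts
$\Theta(t_1)/2<|\dot b(t_1)|\les\ve$.

An interval is connected, so some $\tilde c$ lies in neither set. For this value
$|\dot b|\le\Theta/2$ for all $t\ge0$.
\end{proof}

We fix this frame and call it the rest frame. All estimates of Section \ref{s5} now
hold on $[0,\infty)$, with constants uniform in the small data. Letting $T\to\infty$
in \eqref{sharp}, we get
\begin{equation}\label{blog}
|\dot b|\les\jp t^{-1},\qquad|b|\les\log(2+t).
\end{equation}

\section{Soliton asymptotics}\label{s7}

\subsection{Long time behavior of $z$ and $b$}
In this subsection $t$ is the time of the rest frame.

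{\it Step i)} Let $\tilde I=I+\int_t^\infty I_R=\Gamma\int_t^\infty I^2$, and put
$J(\tau)=t\tilde I(t)$ with $t=e^\tau$. Then $0\le J\les1$. By \eqref{I} and
\eqref{IR},
\[
J'=J(1-\Gamma J)+O(e^{-\kappa_1\tau}).
\]
Hence there is a uniform constant $C_1$ such that $J'\ge J/4$ whenever
$C_1e^{-\kappa_1\tau}\le J\le1/(2\Gamma)$. There are two possibilities. Either
$J\le C_1e^{-\kappa_1\tau}$ for all $\tau\ge\tau_1$, where $\tau_1$ is a large
uniform constant. Or $J$ reaches $1/(2\Gamma)$, stays above this value, and
converges to the stable equilibrium: $J=1/\Gamma+O(e^{-\kappa_1\tau})$. Put
$\iota=0$ in the first case and $\iota=1$ in the second. Then
\begin{equation}\label{zas}
|z|^2=\frac\iota{\Gamma t}+O(t^{-1-\kappa_1}).
\end{equation}

{\it Step ii)} Insert the expansion \eqref{tl} into \eqref{P2}. Up to terms whose
integral over $[t,\infty)$ is $O(t^{-1-\kappa_1})$, the derivative $\dot\cP_u$ is a
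real quartic polynomial in $z,\bar z$. We have $V\phi_2-Pq=\phi_2''+k_*^2\phi_2$ and
$V\phi_0-Pq=\phi_0''-\phi_0$. So the coefficient of $|z|^4$ is
\[
2\Re\int(\phi_2''+k_*^2\phi_2)\bar\phi_2'\,dx+4\int(\phi_0''-\phi_0)\phi_0'\,dx
=2k_*^2(|A_+|^2-|A_-|^2)=M\Gamma^2\Lambda .
\]
Since $\dot b\to0$, \eqref{P1} shows that $\cP=\cP_u(\infty)$. Now \eqref{P1},
\eqref{av} and \eqref{zas} give
\[
\dot b=\iota\Lambda/t+O(t^{-1-\kappa_1}+|z|\ell).
\]
As $\int_t^\infty|z|\ell\les t^{-1/2}$, we conclude that
\begin{equation}\label{bas}
b(t)=\iota\Lambda\log t+b_\infty+O(t^{-\kappa_1}).
\end{equation}

{\it Step iii)} Let $Y(0)=S_0+\epsilon(\vp,0)$ with $\epsilon\to0$. We show that
$\iota=1$. Here $c_0=0$ and $|c|+\ve\les\epsilon$. On compact subsets of space-time,
$\Psi/\epsilon$ is uniformly H\"older continuous by the energy estimate. Hence
$\psi^c(0)-s=\epsilon\vp+o(\epsilon)$ locally uniformly. This difference is also
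$O(\epsilon)$ in $L^2$. Thus $\zeta(0)=\epsilon+o(\epsilon)$ and
$I(0)\gtrsim\epsilon^2$.

Since $\cP=\cP_u(\infty)=O(\epsilon^2)$, \eqref{P1} gives $\dot b=O(\epsilon^2)$.
Therefore \eqref{I} and Lemma \ref{nf} imply
\[
|\dot I|\les\epsilon^4+\epsilon^2\tilde\ell+\epsilon\tilde\ell^2 .
\]
Use $\tilde\ell\les\epsilon$ for $t\le\epsilon^{\kappa/4-1}$, and
$[\tilde\ell\,]_{1+\kappa/2}\les1$ for larger $t$. This gives
$\int_0^\infty\tilde\ell=o(1)$ and $\int_0^\infty\tilde\ell^2=o(\epsilon)$. At
$t_0=\epsilon^{\kappa_1-2}$ we thus have $I(t_0)\gtrsim\epsilon^2$, whereas
$t_0^{-1-\kappa_1}=o(\epsilon^2)$. This excludes the first possibility in Step i).

\subsection{Proof of Theorem \ref{odd}}
Here $b\equiv0$, the source $L_0$ in \eqref{L} is odd, and
$[\|L_0\|_{L^2_3}]_1\les1$. By \eqref{hc},
\begin{equation}\label{G}
\|\tau_+^{1/2+\nu}\cG\|_{L^2L^2}\les1 .
\end{equation}
So \eqref{l2} gives, for $1\le t_1<t_2$,
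\[
\|f_u(t_2)-f_u(t_1)\|_{L^2}\les t_1^{-\nu}+t_1^{-1/2}.
\]
Hence $(u,u_t)=W_0(t)\Phi+O(t^{-\nu})$ in $E$, with an odd $\Phi\in E$. Since
$|z|\les t^{-1/2}$ and $\nu\le1/2$, the asserted rate follows.

For the optimality, pair both components of \eqref{S} with $\vp$:
\[
\jp{r,\vp}=(\zeta,\dot\zeta)-\jp{W_0(t)\Phi,\vp}.
\]
The last term belongs to $L^2(0,\infty)$. This is the dual of the first bound in
\eqref{l2}, applied to sources $a(t)\vp$ and $a(t)\Omega^{-1}\vp$. If $\iota=1$,
then $(\zeta,\dot\zeta)\notin L^2(0,\infty)$ by \eqref{zas}. \qed

\subsection{Proof of Theorem \ref{main}}
Now $(t',x')$ are the coordinates of the rest frame and $(t,x)$ the original ones.

{\it Step i)} For a source $Q$ put $\|Q\|_*=\|\int e^{it\Omega}Q\,dt\|_{L^2}$. Up to
a constant, $\|Q\|_*^2$ is the integral of $\omega|\tilde Q|^2$ over the hyperbola
$\omega=\jp k$ with the Lorentz invariant measure $dk/\omega$. Here $\tilde Q$ is the
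space-time Fourier transform. The boost changes $\omega$ by a bounded factor.
Therefore $\|Q\|_*$ may be estimated in the rest frame.

We have $\|Q\|_*\le\|Q\|_{L^1L^2}$. If $Q$ is supported in a time interval of length
at most $R$, $R\ge1$, then also
\begin{equation}\label{quarter}
\|Q\|_*\les R^{1/4}\|Q\|_{L^2L^2_1}.
\end{equation}
Indeed, for $|k|\le R^{-1/2}$ use $|\tilde Q|\les R^{1/2}\|Q\|_{L^2L^2_1}$. For
$|k|\ge R^{-1/2}$ use $|dk|\les R^{1/2}d\omega$, Minkowski's inequality in $x$, and
Plancherel's theorem in $t$.

{\it Step ii)} Regard $\tilde u=\chi(t')u$ as a function on space-time. By
\eqref{L},
\[
\K\tilde u=\chi(t')\cG+\chi(t')L_0+L_1,\qquad
L_1=2\chi'(t')u_{t'}+\chi''(t')u .
\]
Let $D=\{t_1\le t\le t_2\}$ with $t_1$ large. On $D\cap\{t'\ge0\}$ we have
$t'+|x'|\ge t_1/\gamma$. The bound \eqref{G} holds in the rest frame, so
$\|1_D\chi\cG\|_*\les t_1^{-\nu}$. The source $L_1$ is supported in $1\le t'\le2$
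and is bounded in $L^2_\sigma$. Hence $\|1_DL_1\|_*\les t_1^{-\sigma}$.

By \eqref{L}, \eqref{sharp} and \eqref{blog}, $[\|L_0\|_{L^2_3}]_{1-\eta'}<\infty$
for every $\eta'>0$. On dyadic intervals in $t'\ge t_1/(2\gamma)$ we apply
\eqref{quarter} and obtain $O(t_1^{\eta'-1/4})$ in total. On the rest of $D$ we have
$|x'|\ge t_1/(2\gamma)$, and the $L^1L^2$ norm of $\chi L_0$ there is $O(t_1^{-2})$.

Thus the profile of $\tilde u$ in the original frame converges. For some $\Phi\in E$,
\begin{equation}\label{ut}
\|(\tilde u,\tilde u_t)-W_0(t)\Phi\|_E\les t^{-\nu}+t^{\eta'-1/4}.
\end{equation}

{\it Step iii)} Put $y(t)=ct+\gamma^{-1}b(t/\gamma)$. Then \eqref{bas} gives
\eqref{drift}. It remains to compare
\[
\psi-\tilde u=\chi(t')\big(s+\zeta(t')\vp\big)(x'-b(t'))+(1-\chi(t'))\psi
\]
with the kink, on a line $t={\rm const}\gg1$. On this line
\[
t'=t/\gamma-cx',\qquad\gamma(x-y(t))=x'-b(t/\gamma).
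\]
For $|x'|\le t/(2\gamma)$ we have $\chi(t')=1$ and
\[
|b(t')-b(t/\gamma)|\les|x'|/t,\qquad|\dot b(t')|\les1/t,\qquad|z(t')|\les t^{-1/2}.
\]
So this region contributes $O(t^{-1/2})$ to the energy norm of
$Y-(\tilde u,\tilde u_t)-S_c(x-y(t))$. For $|x'|\ge t/(2\gamma)$, the kinks are
exponentially close to $a_\pm$ and the internal mode is exponentially small, by
\eqref{blog}. Finally, on the support of $1-\chi(t')$ we have $|c||x|\ge t-2$, hence
$|x|-t\gtrsim t$. There $\psi-a_\pm$ has energy norm $O(t^{-\sigma})$ by
\eqref{ext}. Together with \eqref{ut}, this proves \eqref{S} and \eqref{rate}. \qed

\appendix
\section{Proof of Proposition \ref{half}}

\subsection{Two linear lemmas}

\begin{lemma}
Let $1/4<\beta<1/2$, $t\ge0$, and let $v$ be real and odd. Then
\begin{gather}
|v(t,x)|\les\tau_+^{-1/4}\tau_-^{1/4-\beta}\|f_v(t)\|_{L^2_\beta},\label{a1}\\
\|Zv(t)\|_{L^2}+\|(\tau_+/\tau_-)^{1/2}v(t)\|_{L^2}\les\|f_v(t)\|_{L^2_1}.\label{a2}
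\end{gather}
\end{lemma}
\begin{proof}
We have $v=-\Im(G_t*f_v)$, where $G_t$ is the kernel of $\Omega^{-1}e^{-it\Omega}$.
It is a constant times $H_0^{(2)}(\sqrt{t^2-x^2})$ for $|x|<t$, and a constant times
$K_0(\sqrt{x^2-t^2})$ for $|x|>t$. Hence $|G_t(x)|\les|t^2-x^2|^{-1/4}$. Also
$\|G_t\|_{L^2}\les1$ by Plancherel's theorem. For \eqref{a1} it suffices to show that
for $x\ge0$
\[
\int|G_t(x-x')|^2\jp{x'}^{-2\beta}dx'\les\tau_+^{-1/2}\tau_-^{1/2-2\beta}.
\]
If $t+x\le1$, or in the region $|x'|\ge(t+x)/2$, the $L^2$ bound gives
$O(\tau_+^{-2\beta})$, which is enough. In the remaining case the integral is at most
\[
C\tau_+^{-1/2}\int|t-x+x'|^{-1/2}\jp{x'}^{-2\beta}dx'
\les\tau_+^{-1/2}\tau_-^{1/2-2\beta}.
\]

Next, a computation with \eqref{J} gives
\begin{equation}\label{xf}
e^{-it\Omega}xf_v=Zv+i\Omega^{-1}v^*,\qquad v^*=\partial_x(tv_t+xv_x)-xv .
\end{equation}
Thus $\|Zv\|_{L^2}^2+\|v^*\|_{H^{-1}}^2=\|xf_v\|_{L^2}^2$. Test $v^*$ with
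$\phi=1_{x>0}\,v/\tau_-$, which lies in $H^1$ because $v(t,0)=0$. Since
$tv_t+xv_x=Zv+(t-x)(v_t-v_x)$ and $|(t-x)\phi_x|\les|v|+|v_x|$, we get
\[
\int_0^\infty\frac{xv^2}{\tau_-}\,dx
=-\jp{v^*,\phi}-\int(tv_t+xv_x)\phi_x\,dx\les\|f_v\|^2_{L^2_1}.
\]
Now \eqref{a2} follows from $\tau_+\le\tau_-+2|x|$.
\end{proof}

\begin{lemma}\label{trace}
Let $\K w=Q$ for $t>0$. Suppose that
\begin{gather*}
\|f_w(0)\|_{L^2}+\|Q\|_{L^1L^2}\le B_0\le B_1,\\
\|xf_w(0)\|_{L^2}+\|xQ(0)\|_{L^2}+\|\tau_-^{1/2+\nu_1}ZQ\|_{L^2L^2}\le B_1 .
\end{gather*}
Then for $1/2\le\theta\le1$, $R\ge1$ and almost every $x_0$,
\[
\|w_x(\cdot,x_0)\|_{L^2(R,2R)}\les\jp{x_0}R^{-1/4-\theta/2}B_0^{1-\theta}B_1^\theta .
\]
\end{lemma}
\begin{proof}
Extend $w$ to $t\in\R$ as $w^0+w^1$. Here $w^0$ is the free wave with the data of
$w$, and $w^1$ is the retarded solution with source $1_{t>0}Q$. In this proof a hat
denotes the Fourier transform in $t$ at $x=x_0$. Let $k=\sqrt{(\omega+i0)^2-1}$,
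$\Im k\ge0$, and put $\vartheta(\omega)=|k|/\jp\omega$. The measure
$d\omega/\vartheta$ is comparable to $|dk|$ for $|\omega|\ge1/2$.

{\it Step i)} We claim that, in $L^2(d\omega)$,
\begin{equation}\label{tr}
\|\vartheta^{-1/2}\widehat{w_x}\|+\|\vartheta^{1/2}\widehat{w_t}\|\les B_0,\qquad
\|\vartheta^{1/2}\widehat{Zw}\|\les B_1 .
\end{equation}
For a free wave with profile $f$, the transform vanishes for $|\omega|<1$. For
$\omega>1$ it is a constant times
$k^{-1}\sum_\pm e^{\pm ikx_0}(\mathcal Ff)(\pm k)$, where $\mathcal F$ is the Fourier
transform in $x$. By \eqref{xf}, $Zw^0$ is a free wave with profile
$-i\Omega xf_w(0)$. So \eqref{tr} for $w^0$ follows from Plancherel's theorem.

For the retarded solution,
\begin{gather*}
\widehat{w^1}=\frac i{2k}(T_+Q+T_-Q),\qquad
\widehat{w^1_x}=\frac12(T_+Q-T_-Q),\\
T_\pm Q=\iint_{t>0,\ \pm(x-x_0)>0}e^{i\omega t+ik|x-x_0|}Q\,dx\,dt .
\end{gather*}
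Moreover, $Zw^1$ is the retarded solution with source $1_{t>0}ZQ+\delta(t)xQ(0)$. It
is therefore enough to prove, for smooth compactly supported $Q$, that
\[
\|\vartheta^{-1/2}T_\pm Q\|\les\|Q\|_{L^1L^2},\qquad
\|\vartheta^{-1/2}\jp\omega^{-1}T_\pm Q\|\les\|\tau_-^{1/2+\nu_1}Q\|_{L^2L^2}.
\]
The first bound then also covers the $\delta(t)$ term. On $|\omega|>1$, the first
bound follows from the theorems of Minkowski and Plancherel, and the second is
\eqref{l3} for $1_{\pm(x-x_0)>0}Q$. On $|\omega|<1$,
\[
|T_\pm Q|\le\int_0^\infty e^{-|k|x}\|Q(\cdot,x_0\pm x)\|_{L^1_t}\,dx .
\]
Both right-hand sides dominate $\|Q\|_{L^2_xL^1_t}$. For $1/2\le|\omega|<1$ we use the
boundedness of the Laplace transform on $L^2(0,\infty)$, and for $|\omega|\le1/2$ the
Cauchy inequality. This proves \eqref{tr}.

{\it Step ii)} Since $tw_x=Zw-x_0w_t$, \eqref{tr} gives
$\|\vartheta^{1/2}\partial_\omega\widehat{w_x}\|\les\jp{x_0}B_1$. Put
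\[
h=1/R,\qquad\vartheta_h=\vartheta+h^{1/2},\qquad
\Delta(\omega)=\widehat{w_x}(\omega+h)-\widehat{w_x}(\omega).
\]
We have $\vartheta_h(\omega+h)\approx\vartheta_h(\omega)$ and
$\int_\omega^{\omega+h}\vartheta^{-1}\les h/\vartheta_h(\omega)$. Hence \eqref{tr} and
the Cauchy inequality give
\[
\int\vartheta_h^{-1}|\Delta|^2d\omega\les B_0^2,\qquad
\int\vartheta_h|\Delta|^2d\omega\les h^2\jp{x_0}^2B_1^2 .
\]
By H\"older's inequality and $\vartheta_h^{2\theta-1}\ge h^{\theta-1/2}$,
\[
\|\Delta\|^2\les h^{1/2+\theta}\jp{x_0}^2B_0^{2-2\theta}B_1^{2\theta}.
\]
Finally, $\Delta$ is the transform of $(e^{iht}-1)w_x$, and $|e^{iht}-1|\gtrsim1$ on
$[R,2R]$.
\end{proof}

\subsection{The nonlinear estimates}
Because $p>3$, we can choose $\beta$ and $\beta_0$ with
\[
\frac14+\frac1{2(p-1)}<\beta<\beta_0<\frac12<\beta_0+\frac\nu2 .
\]
We put
\[
\nu_1=(p-1)\Big(\beta-\frac14\Big)-\frac12>0,\qquad
\beta_1=\min\Big\{\sigma,\beta_0+\frac\nu2\Big\}\in\Big(\frac12,\frac34\Big).
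\]

{\it Step i) Truncation.} Fix an even $\chi_0\in C_0^\infty(-2,2)$ equal to $1$ on
$[-1,1]$. For $N=1,2,4,\dots$ let $v^N$ be the odd solution of
\[
\K v^N=g(v^N)+1_{t\le N}L,\qquad(v^N,v^N_t)(0)=\chi_0(x/N)(v,v_t)(0).
\]
It is continuous in time with values in $E_1$. By finite propagation speed, $v^N=v$
for $t+|x|\le N$. Put $v^{1/2}=0$ and
\[
D_N=v^N-v^{N/2},\qquad Q_N=g(v^N)-g(v^{N/2}).
\]
On the supports of $D_N$ and $Q_N$ we have $\tau_+\gtrsim N$. For fixed $N_0$ define
the continuous majorant
\[
\mathcal M(T)=\max_{N\le N_0}\ \sup_{t\le T}\|f_{v^N}(t)\|_{L^2_\beta},\qquad
\mathcal M(0)\les\delta_0 .
\]
We show that $\mathcal M\les\delta_0$ as long as $\mathcal M$ is below a small fixed
constant. In Steps ii) and iii) all norms are taken over $[0,T]$, and $N\le N_0$. By
\eqref{a1},
\begin{equation}\label{pot}
|v^N|^{p-1}\les\mathcal M^{p-1}\tau_+^{-1/2-\nu}\tau_-^{-1/2-\nu_1}.
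\end{equation}

{\it Step ii) Differences.} From \eqref{pot},
\begin{equation}\label{QN}
N^{\nu/2}\|Q_N\|_{L^1L^2}\les\|\tau_+^{1/2+\nu}Q_N\|_{L^2L^2}
\les\mathcal M^{p-1}\|D_N\|_{\mathcal X}.
\end{equation}
The data of $D_N$ are $O(\delta_0N^{-\sigma})$ in $E$. Its localized source is
$O(\delta_0N^{-\beta_0})$ in $L^2L^2_3$. So \eqref{l1} gives, for small $\mathcal M$,
\begin{equation}\label{DN}
\|D_N\|_{\mathcal X}\les\delta_0N^{-\beta_0}.
\end{equation}

{\it Step iii) Weights.} Let $B_N=\sup_t\|f_{v^N}\|_{L^2_1}$ and $Q=g(v^N)$. By
\eqref{J} and an integration by parts in time,
\[
x\int_0^te^{i\tau\Omega}Q\,d\tau=i\int_0^te^{i\tau\Omega}\Omega^{-1}ZQ\,d\tau
-i\,e^{i\tau\Omega}\Omega^{-1}xQ\,\Big|_{\tau=0}^{\tau=t}.
\]
The function $Q$ vanishes at $x=0$, so $|ZQ|\les|v^N|^{p-1}|Zv^N|$. Now \eqref{pot}
and \eqref{a2} give
\[
\|\tau_-^{1/2+\nu_1}ZQ\|_{L^2L^2}+\sup_t\|xQ\|_{L^2}\les\mathcal M^{p-1}B_N .
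\]
The initial profile is $O(\delta_0N^{1-\sigma})$ in $L^2_1$. By \eqref{l2}, the source
$1_{t\le N}L$ contributes $O(\delta_0N^{1-\beta_0})$. The unweighted norm of $f_{v^N}$
is $O(\delta_0)$ by \eqref{DN}. Using \eqref{l3}, we obtain
$B_N\les\delta_0N^{1-\beta_0}+\mathcal M^{p-1}B_N$. Hence
\begin{equation}\label{BN}
B_N\les\delta_0N^{1-\beta_0}.
\end{equation}
Interpolation between \eqref{DN} and \eqref{BN} gives
$\|f_{D_N}\|_{L^2_\beta}\les\delta_0N^{\beta-\beta_0}$. These bounds are summable, so
$\mathcal M\les\delta_0$.

By continuity, for small $\delta_0$, the estimates \eqref{pot}--\eqref{BN} hold for
all $N$ and all $t\ge0$, with $\mathcal M\les\delta_0$. Summing \eqref{QN} over $N$, we
obtain the first bound in \eqref{hc}.

{\it Step iv) Local decay.} Write $w=\sum_Nw_N$, where $\K w_N=Q_N$ and $w_N$ has the
initial data of $D_N$. On the support of $Q_N$ we have
$\tau_+^{-1/2-\nu}\les N^{-\nu/2}\jp t^{-1/2-\nu/2}$. So \eqref{pot}, \eqref{a2} and
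\eqref{BN} give
\[
\|\tau_-^{1/2+\nu_1}ZQ_N\|_{L^2L^2}\les N^{1-\beta_0-\nu/2}.
\]
Also $\|xQ_N(0)\|_{L^2}\les N^{1-\sigma}$. Together with \eqref{QN} and \eqref{DN},
this shows that Lemma \ref{trace} applies to $w_N$ with $B_0=CN^{-\beta_1}$ and
$B_1=CN^{1-\beta_1}$. Choose $\kappa>0$ with $\theta=1/2+2\kappa<\beta_1$; then
$\kappa<1/8$. Summing over $N$, and then integrating in $x$ from $w(t,0)=0$, we get
\[
\|w_x(\cdot,x)\|_{L^2(R,2R)}\les\jp xR^{-1/2-\kappa},\qquad
\|w(\cdot,x)\|_{L^2(R,2R)}\les\jp x^2R^{-1/2-\kappa}.
\]
These are the required bounds for $w$ and $w_x$ in $L^2_{-3}$.

To estimate $w_t$, multiply $\K w=g(v)$ by $\chi_1(t/R)^2\jp x^{-6}w$ and integrate by
parts. Here $\chi_1\in C_0^\infty(1/2,4)$ equals $1$ on $[1,2]$. We find
\[
\int_R^{2R}\|w_t\|^2_{L^2_{-3}}dt\les\int_{R/2}^{4R}
\big(\|w\|^2_{L^2_{-3}}+\|w_x\|^2_{L^2_{-3}}+\|g(v)\|^2_{L^2_{-3}}\big)dt .
\]
By \eqref{a1}, $|g(v)|\les|v|^3\les\jp t^{-3\beta}\jp x$, and $3\beta>9/8>1+\kappa$. So
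the right-hand side is $O(R^{-1-2\kappa})$. Bounded times are covered by the energy
estimate. This proves the second bound in \eqref{hc}. \qed

\section{Proof of Lemma \ref{boost}}

We have $\K\Psi=O(|\Psi|)$. So the energy of $\Psi$ on any fixed bounded part of the
line $t=cx$ is $O(d_0^2)$.

Consider the region $x\ge R+|t|$, $R\ge1$; the region $x\le-R-|t|$ is treated in the
same way. There
\[
\Psi_{tt}-\Psi_{xx}+U'(a_++\Psi)=O\big(e^{-(1-|c_0|)|t|}|\Psi|\big).
\]
While $|\Psi|$ is small, the density $\frac12(\Psi_t^2+\Psi_x^2)+U(a_++\Psi)$ is
comparable to $\Psi_t^2+\Psi_x^2+\Psi^2$, and energy can only leave through the null
boundary. Let $e_R$ be the initial energy in $x\ge R$. By Gronwall's inequality and
continuity, the energy on each slice $t={\rm const}$ of the region is $O(e_R)$, and
$|\Psi|\les d_0$ there. Since $e_R\les d_0^2R^{-2\sigma}$, this proves the second bound
in \eqref{ext}.

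Now apply the energy identity between the lines $t=0$ and $t=cx$, inside the same
region. It gives
\[
\int_{x\ge R/(1-|c|)}(\Psi_t^2+\Psi_x^2+\Psi^2)(cx,x)\,dx\les e_R .
\]
Multiply by $R^{2\sigma-1}$ and integrate over $R\ge1$. The right-hand side becomes
$O(d_0^2)$. The line $t=cx$ is the line $t'=0$, so the first bound in \eqref{ext}
follows. \qed

\section{Examples}

Potentials for the odd case are constructed in \cite{KK1}. We give examples satisfying
{\bf U1--U3} on the whole line. They start from a square well, an idea taken from
\cite{KKK}.

Let $W$ be smooth and equal to $m^2>0$ outside a compact set. Suppose that
$-\partial_x^2+W$ has lowest eigenvalue $0$, with eigenfunction $\phi>0$. Define
\[
s(x)=\int_0^x\phi,\qquad U(s(x))=\phi(x)^2/2 .
\]
Then $U'(s)=s''$, $U''(s)=W$ and $F''(s)=-W'/\phi$. Near $a_\pm=s(\pm\infty)$ we have
$U=\frac{m^2}2(\psi-a_\pm)^2$, and we extend $U$ by these parabolas. After scaling to
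$m=1$, condition {\bf U1} holds. Also
\begin{equation}\label{qe}
2\int qe\,dx=-\int W'\,\frac{\vp^2e}\phi\,dx=\int(W-m^2)\Big(\frac{\vp^2e}\phi\Big)'dx .
\end{equation}

{\it The square well.} Let $W=-1/3$ for $|x|<l=\pi/\sqrt3$, and $W=1$ otherwise. The
lowest eigenvalue is $0$, with $\phi=\cos(x/\sqrt3)$ in the well. Since
$l\sqrt{4/3}=2\pi/3\in(\pi/2,\pi)$, there are exactly two eigenvalues and no threshold
resonance. The second one is $\mu^2=\theta^2/l^2-1/3$, where $\theta\in(\pi/2,2\pi/3)$
solves $\sin\theta=3\theta/(2\pi)$. One has $\theta>1.9$, hence $3/4<\mu^2<1$.

Put $k_1=\sqrt{4\mu^2+1/3}$. Then $\pi<k_1l<3\pi/2$. For the odd solution $e$, equal to
$\sin k_1x$ in the well, \eqref{qe} is a nonzero multiple of $\sin k_1l\ne0$. The
reflection coefficient at energy $4\mu^2$ is a nonzero multiple of $\sin2k_1l\ne0$.

Approximate the well in $L^1$ by smooth functions equal to $1$ outside a fixed interval,
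and subtract the lowest eigenvalue. The solutions of the ordinary differential equations
converge locally in $C^1$. So all the properties above persist, and {\bf U1--U3} hold.

{\it Exact order $p$.} Add to such a $U$ a small multiple of $|\psi-a_\pm|^{p+1}$, cut
off near $a_\pm$. Then $V$ and $q$ change little in $L^1(\jp x^2dx)$, so {\bf U2} and
{\bf U3} persist. This gives examples of exact order $p$ for every $p\in(3,5]$.

{\it Nonzero drift.} Fix a smoothed well, scaled to $m=1$. Let $e_\pm$ be the solutions
of $He=4\mu^2e$ equal to $e^{-ik_*|x|}$ for large $\pm x$. Up to a common nonzero factor,
$A_\pm=\int qe_\mp$. Write $e_-=\alpha_1e_++\alpha_2\bar e_+$. Then
$|\alpha_2|^2=1+|\alpha_1|^2$, and $\alpha_1\ne0$ because the well reflects. With
$\xi=\int qe_+$ we have
\[
|A_+|:|A_-|=|\alpha_1\xi+\alpha_2\bar\xi|:|\xi| .
\]
This ratio exceeds $1$ for a suitable argument of $\xi$.

Since $\mu^2>3/4$, for large $x$ we have $\vp^2/\phi=Ce^{\lambda x}$ with $C>0$ and
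$\lambda=1-2\sqrt{1-\mu^2}>0$. Add to $W$ the function $e^{-\lambda x_0}\rho(x-x_0)$,
with real $\rho\in C_0^\infty$, and subtract the lowest eigenvalue again. Let
$x_0\to\infty$ through multiples of $2\pi/k_*$. The perturbation is exponentially small.
So {\bf U2} persists, $\alpha_1$ and $\alpha_2$ converge, and the relative changes of
$\phi$, $\vp$, $e_+$ near $x_0$ tend to zero. By \eqref{qe}, however, $\xi$ changes in
the limit by
\[
-\frac C2\int\rho'(x)e^{(\lambda-ik_*)x}dx,
\]
which can be any complex number. For a suitable $\rho$ and large $x_0$ we therefore get
$|A_+|>|A_-|$. Then {\bf U3} holds and $\Lambda>0$.

\end{document}
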